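\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Rrank}{\operatorname{\mathbb R\text{-}rank}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}}

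\begin{document}

\title[Actions on bundles with low-dimensional fibers]{Actions of simple Lie groups on bundles with low-dimensional fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected, simple, linear Lie group of real rank at least two, acting ergodically on a probability space $(M,\mu)$. We show that every Borel cocycle $\alpha\colon G\times M\to H$, into any Polish group with a length function, is cohomologous to one whose length has finite moments of all orders. In particular, cocycle superrigidity needs no integrability hypothesis. We deduce the analogue of Zimmer's conjecture for arbitrary Borel cocycles. Let $N$ be a closed manifold with volume $\lambda$ and with $\dim N<\Rrank G$. If $H=\Diff^1(N)$, then $M\times_\alpha N$ has an invariant probability measure equivalent to $\mu\times\lambda$. If $H=\Diff^\infty(N)$, then $\alpha$ is smoothly cohomologous to a cocycle into the isometry group of a Riemannian metric. The bound on $\dim N$ is sharp for $\SL(n,\R)$.
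\end{abstract}

\maketitle

\section{Introduction}

A.~Brown, D.~Fisher and S.~Hurtado, and very recently H.~Lee and N.~Miller, have confirmed R.~J.~Zimmer's prediction that a lattice of higher rank can act on a manifold of small dimension only by isometries.

\begin{notation}\label{standing}
Unless something else is specified:
\begin{itemize}
\item $G$ is a connected, linear, real Lie group with simple Lie algebra $\mathfrak g$, and $\Rrank G\ge2$;
\item $n(G)$ is the least dimension of a nontrivial real representation of $\mathfrak g$, so $n(G)>\Rrank G$;
\item $M$ is a standard Borel $G$-space with an ergodic invariant probability measure $\mu$; and
\item $N$ is a closed, connected Riemannian manifold of dimension $d$, with volume $\lambda$.
\end{itemize}
\end{notation}

\begin{thm}[{\cite{BFH1,BFH2}, \cite[Thm.~1.6]{LM}}]\label{known}
A $C^\infty$ action on $N$ of a lattice in $G$ preserves a Riemannian metric if either
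\begin{enumerate}
\item $d<\Rrank G$; or
\item $d<n(G)$, and the action preserves a volume form.
\end{enumerate}
\end{thm}

The bound in (1) is optimal for $\SL(n,\R)$. Better bounds for other groups are in \cite{BFH1,BFH2,ABZ}. Our subject is the corresponding question for actions of $G$ on bundles with fiber $N$.

\begin{defn}
Let $H$ be a Polish group.
\begin{itemize}
\item A \emph{Borel cocycle} is a Borel map $\alpha\colon G\times M\to H$ with $\alpha(gh,m)=\alpha(g,hm)\alpha(h,m)$. It makes no difference whether this is required everywhere or almost everywhere \cite[Thm.~B.9]{Z}, and we require it everywhere.
\item It is \emph{cohomologous} to $\beta$ if there is a Borel map $\phi\colon M\to H$ such that, for each $g$, we have $\beta(g,m)=\phi(gm)^{-1}\alpha(g,m)\phi(m)$ a.e.
\item If $H$ acts on $Z$, then $M\times_\alpha Z$ denotes $M\times Z$ with the action $g(m,z)=(gm,\alpha(g,m)z)$.
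\end{itemize}
\end{defn}

Actions of a lattice $\Gamma$ on $N$ correspond to cocycles $G\times G/\Gamma\to\Diff(N)$. General $G$-spaces $M$ carry many more cocycles. These have been understood when the fiber is the circle $\T$, by an extension of the work of \'E.~Ghys \cite{Ghys}.

\begin{thm}[{Witte--Zimmer \cite{WZ}}]\label{WZthm}
For every Borel cocycle $\alpha\colon G\times M\to\Diff^1(\T)$, the space $M\times_\alpha\T$ has a $G$-invariant probability measure equivalent to $\mu\times\lambda$. Hence $\alpha$ is cohomologous, by absolutely continuous homeomorphisms, to a cocycle into $\Isom(\T)$.
\end{thm}

A.~Navas \cite{Nav} has a related result for Kazhdan groups. Both proofs are confined to dimension one. Our main result allows fibers of any dimension below the rank.

\begin{thm}\label{main}
Let
\begin{itemize}
\item $G$, $M$ and $N$ be as in Notation~\ref{standing}, with $d<\Rrank G$; and
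\item $\alpha\colon G\times M\to\Diff^1(N)$ be a Borel cocycle.
\end{itemize}
Then $M\times_\alpha N$ has a $G$-invariant probability measure equivalent to $\mu\times\lambda$.

Furthermore, if $\alpha$ takes values in $\Diff^\infty(N)$, then, as a cocycle into $\Diff^\infty(N)$, it is cohomologous to a cocycle into the isometry group of a smooth Riemannian metric on $N$.
\end{thm}

When an invariant measure is given, the fiber may be larger.

\begin{thm}\label{vol}
Let
\begin{itemize}
\item $G$, $M$ and $N$ be as in Notation~\ref{standing}, with $d<n(G)$; and
\item $\alpha\colon G\times M\to\Diff^\infty(N)$ be a Borel cocycle, such that $M\times_\alpha N$ has an invariant probability measure that projects to $\mu$.
\end{itemize}
Then $\alpha$ is cohomologous to a cocycle into the isometry group of a smooth Riemannian metric on $N$.
\end{thm}

\begin{eg}
For $G=\SL(n,\R)$, both bounds are sharp. The action on $\R P^{n-1}$, viewed as a cocycle independent of $m$, has no invariant measure. The action of $\SL(n,\Z)$ on $\T^n$ gives a volume-preserving cocycle that is not cohomologous to an isometric one. Also, ``isometric'' cannot be improved to ``finite,'' even for the circle \cite[\S1]{WZ}.
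\end{eg}

In dimension greater than one, the known methods for finding invariant measures use Lyapunov exponents and entropy \cite{BRHW,BDZ}. They require the logarithm of the derivative to be integrable, and a Borel cocycle satisfies no such condition. The main new point of this paper is that, in higher rank, integrability can always be arranged, whatever the target group may be.

\begin{defn}
A \emph{length function} on $H$ is a Borel map $\ell\colon H\to[0,\infty)$ with $\ell(e)=0$, $\ell(h^{-1})=\ell(h)$ and $\ell(hh')\le\ell(h)+\ell(h')$.
\end{defn}

\begin{thm}\label{integrable}
Let
\begin{itemize}
\item $G$ and $M$ be as in Notation~\ref{standing};
\item $H$ be a Polish group with a length function $\ell$; and
\item $\alpha\colon G\times M\to H$ be a Borel cocycle.
\end{itemize}
Then $\alpha$ is cohomologous to a cocycle $\beta$ with the following property. For each compact $C\subset G$, there is a function $\Phi_C\in\bigcap_{p<\infty}L^p(M)$ such that
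$$\ell(\beta(g,m))\le\Phi_C(m)\quad\text{for all $g\in C$ and $m\in M$.}$$
\end{thm}

For the cocycle $G\times G/\Gamma\to\Gamma$ of a lattice, with the word length, such a bound is known from the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR,Sha}. That example also shows that the theorem fails for $\SL(2,\R)$ \cite{BFS}. One consequence is that the form of Zimmer's Superrigidity Theorem proved by Fisher and Margulis for integrable cocycles (see~\ref{FM}) holds for all cocycles.

\begin{cor}\label{superrigid}
Assume $G$ is the group of real points of a simply connected algebraic group, and let $H$ be a real linear algebraic group. Every Borel cocycle $G\times M\to H$ is cohomologous to one of the form $\pi(g)c(g,m)$, where $\pi\colon G\to H$ is a continuous homomorphism and $c$ takes values in a compact subgroup that centralizes $\pi(G)$.
\end{cor}

To pass from measures to metrics, we prove a stability theorem. Here $\Fr(N)$ is the frame bundle of $N$.

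\begin{thm}\label{stability}
Let
\begin{itemize}
\item $G$ be a second countable, locally compact group with Kazhdan's property $(T)$;
\item $M$ be an ergodic $G$-space with invariant probability measure $\mu$; and
\item $\alpha\colon G\times M\to\Diff^\infty(N)$ be a Borel cocycle, such that $M\times_\alpha\Fr(N)$ has an invariant probability measure that projects to $\mu$.
\end{itemize}
Then $\alpha$ is cohomologous to a cocycle into the isometry group of a smooth Riemannian metric on $N$.
\end{thm}

When $M$ is a point, this is the smooth case of \cite[Thm.~1.4]{LM}, and our proof follows the plan of Lee and Miller. At the end of \cite[\S5]{WZ}, Witte and Zimmer ask whether their version of the Thurston Stability Theorem \cite{Th} extends to higher dimensions, and whether smooth cocycles can be straightened smoothly. For $C^\infty$ cocycles on closed manifolds, Theorem~\ref{stability} answers both questions affirmatively (see~\ref{thurston} and~\ref{circle}).

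Section~\ref{prelims} collects background. Theorem~\ref{integrable} is proved in Section~\ref{crucial}, the $C^1$ part of Theorem~\ref{main} in Section~\ref{measures}, and Theorem~\ref{stability} in Section~\ref{stab}. Section~\ref{other} completes the remaining proofs and treats lattices.

\section{Preliminaries}\label{prelims}

\subsection{Mixing}

Let $A=\exp\mathfrak a$ be a maximal split torus of $G$. Choose an inner product on $\mathfrak g$ for which $\Ad A$ is self-adjoint, and let $B(r)$ be the open ball of radius $r$ about $e$ in the associated right-invariant metric. Then
$$B(r)^{-1}=B(r),\quad B(r)B(r')\subset B(r+r'),\quad gB(r)g^{-1}\subset B(\|\Ad g\|\,r).$$
For a smooth vector $\xi$ in a unitary representation $\pi$, let $\|\xi\|_l$ be the sum of the norms $\|\pi(D)\xi\|$, over the monomials $D$ of degree at most $l$ in a fixed basis of $\mathfrak g$.

\begin{thm}[{Cowling \cite{Cow}; see \cite[\S2.4]{KM}}]\label{decay}
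There are $l,c,C>0$ such that, if $\pi$ is a unitary representation of $G$ with no nonzero invariant vector, $\xi$ is a smooth vector, and $X\in\mathfrak a$, then
$$|\langle\pi(\exp X)\xi,\xi\rangle|\le Ce^{-c\|X\|}\|\xi\|_l^2 .$$
\end{thm}

In particular, every nontrivial element of $A$ is ergodic on $M$. For $0<r\le1$, fix a smooth probability density $\varphi_r$ on $G$, supported in $B(r)$, whose derivatives of order at most $l$ have $L^1$ norm $O(r^{-l})$. Then $\|\pi(\varphi_r)\xi\|_l=O(r^{-l}\|\xi\|)$.

\begin{lem}\label{decouple}
There is a constant $C_1$ such that, for every Borel set $E\subset M$, every $r\in(0,1]$, and every $X\in\mathfrak a$,
$$\mu\bigl(B(r)E\cap\exp(X)B(r)E\bigr)\le\mu\bigl(B(3r)E\bigr)^2+C_1r^{-2l}e^{-c\|X\|}.$$
\end{lem}

\begin{proof}
These sets are analytic, hence measurable. The convolution $f=\varphi_r*1_{B(2r)E}$ satisfies $1_{B(r)E}\le f\le1_{B(3r)E}$. Apply Theorem~\ref{decay} to $f-\int f\,d\mu$.
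\end{proof}

\subsection{Cocycles}

For a Borel map $\theta\colon M\to G$, put
\begin{equation}\label{move}
\alpha^\theta(g,m)=\alpha\bigl(\theta(gm)\,g\,\theta(m)^{-1},\,\theta(m)m\bigr).
\end{equation}
This equals $\alpha(\theta(gm),gm)\,\alpha(g,m)\,\alpha(\theta(m),m)^{-1}$, so it is a cocycle cohomologous to $\alpha$.

For a compact metric space $Z$, let $\Prob_\mu(M\times Z)$ be the set of probability measures that project to $\mu$. It is a weak* compact, convex subset of the dual of $L^1(M;C(Z))$. Each element of $G$ acts continuously on it, for any skew product by homeomorphisms. Because $\mu$ is ergodic, almost every ergodic component of an invariant measure in this set also belongs to this set.

\begin{thm}[{Fisher--Margulis \cite[Thm.~1.3]{FM}}]\label{FM}
The conclusion of Corollary~\ref{superrigid} holds for every cocycle $\alpha$ such that $\sup_{g\in C}\log^+\|\alpha(g,m)\|$ is integrable for each compact $C\subset G$.
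\end{thm}

In the rest of this section, $G$ is any second countable, locally compact group. The next lemma is a standard reduction.

\begin{lem}\label{tight}
Let $\alpha\colon G\times M\to H$ be a Borel cocycle. Suppose there are a set $M_0$ of positive measure and a compact set $\mathcal C\subset H$ such that, for each $g$, we have $\alpha(g,m)\in\mathcal C$ for a.e.\ $m\in M_0\cap g^{-1}M_0$. Then $\alpha$ is cohomologous to a cocycle into a compact subgroup of $H$.
\end{lem}

\begin{proof}
Restrict a probability measure in the Haar class to $\{g\mid g^{-1}m\in M_0\}$, and push it forward by $g\mapsto\alpha(g,g^{-1}m)$. Let $K_m\subset H$ be the support of the result. Then $K_{gm}=\alpha(g,m)K_m$. By Fubini's Theorem and ergodicity, $K_m$ is nonempty and compact for a.e.\ $m$.

If $K$ is a nonempty compact set and $h_nK$ converges in the Hausdorff topology, then $\{h_n\}$ is precompact. So $H$ acts on the Polish space of such sets with closed orbits and compact stabilizers. Hence the orbit space is countably separated, and ergodicity gives $K_m=\phi(m)K$ a.e., for a fixed $K$ and a Borel map $\phi$. Then $\phi(gm)^{-1}\alpha(g,m)\phi(m)$ stabilizes $K$.
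\end{proof}

\subsection{Kazhdan's property $(T)$}

\begin{thm}[{Zimmer \cite[Thm.~9.1.1]{Z}}]\label{amenable}
If $G$ has property $(T)$, then every Borel cocycle from $G\times M$ to an amenable locally compact group is cohomologous to a cocycle into a compact subgroup.
\end{thm}

The norm of a signed measure will always be its total variation.

\begin{lem}\label{TV}
Suppose $G$ has property $(T)$, and $\Sigma_n$ are probability measures on a standard Borel $G$-space $M\times_\alpha Z$ that project to $\mu$. If $\|g_*\Sigma_n-\Sigma_n\|\to0$ for every $g$, then, for large $n$, there are invariant probability measures $\Sigma_n'$ that project to $\mu$, with $\|\Sigma'_n-\Sigma_n\|\to0$.
\end{lem}

\begin{proof}
Let $\varphi\in C_c(G)$ be a probability density. By dominated convergence, $\|g_*(\varphi*\Sigma_n)-\Sigma_n\|\to0$, uniformly for $g$ in compact sets. Let $\tau$ be the convolution of $\sum2^{-n}\Sigma_n$ with a probability measure in the Haar class. Then $\tau$ is quasi-invariant and $\varphi*\Sigma_n\ll\tau$. The square roots of the densities of the measures $\varphi*\Sigma_n$ are almost invariant unit vectors in the Koopman representation on $L^2(\tau)$. By property $(T)$, their distance to an invariant unit vector $\xi_n$ tends to $0$. Put $\Sigma'_n=|\xi_n|^2\tau$. Its projection to $M$ is invariant and absolutely continuous, so it is $\mu$.
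\end{proof}

\section{Every cocycle can be made integrable}\label{crucial}

Regard $\ell(\alpha(g,m))$ as the cost of traveling from $m$ to $gm$. Short trips are cheap outside a set of small measure. Since $\Rrank G\ge2$, each point lies on an orbit of a subgroup $\Z^2\subset A$. Mixing forces the expensive points in this plane to form small islands, and we can travel around them. We use a renormalization scheme of a kind familiar in dependent percolation \cite{Szn,DRS}.

The first lemma makes the cost locally bounded along orbits.

\begin{lem}\label{local}
Let $V$ be a compact, symmetric neighborhood of $e$. There are Borel maps $\theta\colon M\to V$ and $u\colon M\to[0,\infty)$ such that:
\begin{enumerate}
\item $\ell(\alpha^\theta(g,m))\le u(m)+u(gm)$ for all $g\in V$ and $m\in M$;
\item for each compact $C\subset G$, there is a finite Borel function $u_C$ with $u(gm)\le u_C(m)$ for all $g\in C$ and $m\in M$; and
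\item if $g\mapsto\|\ell(\alpha(g,\cdot))\|_{L^p}$ is bounded on compact sets, then $u_C\in L^p$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $|\cdot|$ for Haar measure, which is bi-invariant. For a Borel function $F\colon G\to[0,\infty)$ and a compact set $C$, let $q_C(F)$ be the least integer $n\ge0$ with $|\{g\in C\mid F(g)>n\}|<|V|/2$. Define
\begin{gather*}
w(m)=q_{V^4}\bigl(g\mapsto\ell(\alpha(g,m))\bigr),\\
u(m)=q_V\bigl(g\mapsto w(gm)\bigr),\qquad u_C(m)=q_{VC}\bigl(g\mapsto w(gm)\bigr).
\end{gather*}
Then (2) is immediate, and (3) follows from the inequality of Chebyshev and Fubini's Theorem.

Let $g\in V^3$. The conditions $\ell(\alpha(h,m))\le w(m)$ and $\ell(\alpha(hg^{-1},gm))\le w(gm)$ each hold for more than half of the $h\in V$. Some $h$ satisfies both, so
$$\ell(\alpha(g,m))\le w(m)+w(gm)\quad\text{for }g\in V^3 .$$
The set of $v\in V$ with $w(vm)\le u(m)$ has positive measure for each $m$, so we can select such an element $\theta(m)$ in a Borel way \cite[Cor.~18.7]{K}. Now (1) follows from \eqref{move}.
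\end{proof}

\begin{proof}[Proof of Theorem~\ref{integrable}]
\

\step1{We fix constants.}
Let $X_1,X_2\in\mathfrak a$ be orthonormal. Choose $\kappa\ge1$ with $\|\Ad\exp X\|\le e^{\kappa\|X\|}$ for $X\in\mathfrak a$. With $l,c,C_1$ as in Lemma~\ref{decouple}, choose a positive integer $R$ with $cR\ge8l\kappa+1$. Put $b=2R+1$ and $\delta=1/(2b^4)$. Choose $T\ge1$ so large that
\begin{equation}\label{T}
b^4C_1e^{-Tb^k}\le\tfrac12\,\delta\,2^{-2^{k+1}}\quad\text{for all }k\ge0 .
\end{equation}
For $t\in\Z^2$, put $a(t)=\exp\bigl(T(t_1X_1+t_2X_2)\bigr)$. Let $e_1,e_2$ be the standard basis of $\Z^2$.

Take a basis $\{Y_i\}$ of $\mathfrak g$ consisting of common eigenvectors of $\Ad A$, and let
$$\Theta=\{\exp(\tau Y_i)\mid|\tau|\le1,\ 1\le i\le\dim G\}.$$
Let $V$ be a compact, symmetric set that contains $B(1)$, $\Theta$, $a(e_1)$ and $a(e_2)$. Replacing $\alpha$ by the cocycle $\alpha^\theta$ of Lemma~\ref{local}, we may assume that
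\begin{equation}\label{base}
\ell(\alpha(g,m))\le u(m)+u(gm)\quad\text{for }g\in V .
\end{equation}
Choose $D$ with $\mu\{u_V>D\}\le\delta/2$.

\step2{Bad squares are rare.}
Let $\Lambda=\{0,\dots,b-1\}^2$. Define Borel sets $E_k\subset M$ as follows. Put $E_0=\{u>D\}$. Let $m\in E_{k+1}$ if there are $s,s'\in\Lambda$ with $\|s-s'\|_\infty\ge R$, such that both $a(b^ks)m$ and $a(b^ks')m$ belong to $E_k$. One should think of $m\in E_k$ as saying that the square of side $b^k$ with corner $m$ is bad.

Let $r_k=e^{-4\kappa Tb^k}$ and $p_k=\mu(B(3r_k)E_k)$. We claim that
\begin{equation}\label{rare}
p_k\le\delta\,2^{-2^k}.
\end{equation}
For $k=0$ this holds because $B(3r_0)E_0\subset VE_0\subset\{u_V>D\}$.

For $s\in\Lambda$, conjugation by $a(b^ks)$ maps $B(3r_{k+1})$ into $B(3e^{-2\kappa Tb^{k+1}})$, which is contained in $B(r_k)$ because $b\ge3$. Thus, if $m\in B(3r_{k+1})E_{k+1}$, then $a(b^ks)m$ and $a(b^ks')m$ lie in $B(r_k)E_k$, for one of fewer than $b^4$ pairs with $\|s-s'\|_\infty\ge R$. Lemma~\ref{decouple} gives
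$$p_{k+1}\le b^4\bigl(p_k^2+C_1r_k^{-2l}e^{-cRTb^k}\bigr)\le b^4p_k^2+b^4C_1e^{-Tb^k}.$$
By \eqref{T}, this proves \eqref{rare} inductively.

\step3{It is cheap to travel between neighboring good squares.}
Let $m\notin E_{k+1}$. Call a row or column of $\Lambda$ \emph{clean for $m$} if $a(b^ks)m\notin E_k$ for all of its sites $s$. At most $R$ rows and at most $R$ columns fail to be clean. Since $b=2R+1$, we have two facts.
\begin{enumerate}
\item[(a)] Any two points outside $E_{k+1}$ have a common clean row and a common clean column.
\item[(b)] Any two sites on clean lines for $m$ are joined by a lattice path of at most $3b$ steps that stays on clean lines.
\end{enumerate}

We choose a base point $h_k(m)m$ in each good square. Put $h_0(m)=e$. For $m\notin E_{k+1}$, let $s(m)$ be the lexicographically first site on a clean row, and put
$$h_{k+1}(m)=h_k\bigl(a(b^ks(m))m\bigr)\,a(b^ks(m)).$$
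When $m,gm\notin E_k$, define
$$c_k(g,m)=\ell\Bigl(\alpha\bigl(h_k(gm)\,g\,h_k(m)^{-1},\,h_k(m)m\bigr)\Bigr).$$
This is the cost of traveling between the two base points. It is symmetric in the two points, and $c_k(g'g,m)\le c_k(g',gm)+c_k(g,m)$ whenever the terms are defined.

Say that $g$ is \emph{$k$-admissible} if either
\begin{enumerate}
\item[(i)] $g=a(\pm b^ke_i)$ for some $i$; or
\item[(ii)] $a(t)ga(t)^{-1}\in\Theta$ for all $t\in\{0,\dots,b^k-1\}^2$.
\end{enumerate}
Put $D_k=2D(7b)^k$. We claim that
\begin{equation}\label{cheap}
c_k(g,m)\le D_k\quad\text{if $g$ is $k$-admissible and }m,gm\notin E_k .
\end{equation}
For $k=0$, this follows from \eqref{base}. Assume it for $k$, and let $g$ be $(k+1)$-admissible, with $m,gm\notin E_{k+1}$.

There are sites $s$ and $s'$, on clean lines for $m$ and $gm$ respectively, such that $a(b^ks')\,g\,a(b^ks)^{-1}$ is $k$-admissible. Indeed, if $g=a(b^{k+1}e_1)$, use (a) to find a common clean row, and let $s$ and $s'$ be its last and first sites. The other cases of (i) are symmetric. In case (ii), let $s=s'$ be any site on a common clean row.

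Now travel from $s(m)$ to $s$ by (b), cross over to $s'$, and travel to $s(gm)$ by (b). This takes at most $6b+1$ moves, each $k$-admissible and between points outside $E_k$. So $c_{k+1}(g,m)\le(6b+1)D_k\le D_{k+1}$, as claimed.

\step4{We define the new cocycle.}
Let $k(m)$ be the least $k$ such that
$$a(b^js)m\notin E_j\quad\text{for all $j\ge k$ and all $s\in\Z^2$ with }\|s\|_\infty\le b .$$
By \eqref{rare}, $k(m)$ is finite a.e., and $\mu\{k(\cdot)>j\}=O(2^{-2^j})$. Since $D_j$ grows only exponentially, the function $m\mapsto D_{k(m)}$ belongs to every $L^p$. Put $\theta(m)=h_{k(m)}(m)$, and put $\theta(m)=e$ on the null set where $k(m)=\infty$.

For $j\ge k(m)$, all of the relevant squares of side $b^j$ are good, so \eqref{cheap} shows that the cost from $h_j(m)m$ to $h_{j+1}(m)m$ is at most $2bD_j$. Hence, for $k\ge k(m)$, the cost from $\theta(m)m$ to $h_k(m)m$ is at most $\sum_{j<k}2bD_j\le D_k$.

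Let $g=\exp(\tau Y_i)\in\Theta$, and let $\chi\in\mathfrak a^*$ be the weight of $Y_i$. Put $k=\max\{k(m),k(gm)\}$. For $j=1,2$, let $\epsilon_j=1$ if $\chi(X_j)>0$, and $\epsilon_j=0$ otherwise. Let $\sigma=a(-b^k\epsilon)$. For $t\in\{0,\dots,b^k-1\}^2$ we have $\chi(\log a(t-b^k\epsilon))\le0$, so $\sigma g\sigma^{-1}$ is $k$-admissible. Therefore
$$c_k(g,m)\le c_k(\sigma^{-1},\sigma gm)+c_k(\sigma g\sigma^{-1},\sigma m)+c_k(\sigma,m)\le2D_k+D_k+2D_k .$$
Together with the preceding paragraph, this gives
$$\ell(\alpha^\theta(g,m))\le7D_k\le7\bigl(D_{k(m)}+D_{k(gm)}\bigr).$$
So $\|\ell(\alpha^\theta(g,\cdot))\|_{L^p}$ is bounded for $g\in\Theta$, for each $p<\infty$.

Every compact subset of $G$ lies in a power of $\Theta$, so these norms are bounded on compact sets. Apply Lemma~\ref{local} once more, now to $\alpha^\theta$, and call the resulting cocycle $\beta$. If $C\subset V^n$, we may take $\Phi_C=2n\,u_{V^n}$.
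\end{proof}

\begin{proof}[Proof of Corollary~\ref{superrigid}]
Apply Theorem~\ref{integrable} to $\ell(h)=\log\max\{\|h\|,\|h^{-1}\|\}$, and then apply Theorem~\ref{FM}.
\end{proof}

\section{Invariant measures}\label{measures}

In this section, $d<\Rrank G$ and $\alpha\colon G\times M\to\Diff^1(N)$. Apply Theorem~\ref{integrable} to
$$\ell(f)=\log\max\bigl\{\sup\nolimits_x\|D_xf\|,\ \sup\nolimits_x\|D_x(f^{-1})\|\bigr\}.$$
A cohomology in $\Diff^1(N)$ preserves the class of $\mu\times\lambda$, so we may assume that $\alpha$ itself satisfies the conclusion of that theorem. Let $Y=M\times_\alpha N$.

For lattices, the following result is due to Brown, Damjanovi\'c and Zhang \cite{BDZ}. We use their strategy, and prove directly the form of the invariance principle of Ledrappier \cite{Led} and Avila--Viana \cite{AV} that is needed.

\begin{prop}\label{Ainv}
Every $A$-invariant measure $\nu\in\Prob_\mu(Y)$ is $G$-invariant.
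\end{prop}

\begin{proof}
Since $A$ is ergodic on $M$, we may assume that $\nu$ is $A$-ergodic. By the multiplicative ergodic theorem for abelian groups (see \cite{BRHW}), there are $\chi_1,\dots,\chi_d\in\mathfrak a^*$ such that the fiberwise Lyapunov exponents of $\exp X$ are the numbers $\chi_i(X)$. Because $d<\dim\mathfrak a$, some $X\ne0$ is in the kernel of every $\chi_i$. For $a=\exp X$, we have
\begin{equation}\label{zero}
\int\log^+\bigl\|\bigl(D_x\alpha(a^n,m)\bigr)^{-1}\bigr\|\,d\nu(m,x)=o(n).
\end{equation}
Let $W\in\mathfrak g$ satisfy $(\Ad a)W=\rho W$ with $0<\rho<1$, and let $v=\exp W$. We show that $v$ preserves $\nu$. The same argument applies with $a^{-1}$ in place of $a$. This suffices, because the eigenspaces of $\Ad a$ for eigenvalues other than $1$ generate a nonzero ideal of $\mathfrak g$.

Let $(\epsilon_n)_{n\in\Z}$ be independent and uniform on $\{0,1\}$, and let $y$ have law $\nu$, independently. Put
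$$z_n=\exp\Bigl(\sum_{j\ge0}\rho^j\epsilon_{n-j}W\Bigr),\qquad y_n=(m_n,x_n)=z_na^ny .$$
The process $(\epsilon_n,y_n)$ is stationary, and $y_n=v^{\epsilon_n}a\,y_{n-1}$. Let $h=I(\epsilon_1;y_1)$ be the mutual information, and write $\epsilon=(\epsilon_1,\dots,\epsilon_n)$. Given $\epsilon_{j+1},\dots,\epsilon_n$, the points $y_j$ and $y_n$ determine each other, and $(\epsilon_j,y_j)$ is independent of these variables. So the chain rule gives $I(\epsilon;y_n)=nh$.

\step1{We have $h=0$.}
Using dyadic cubes in finitely many charts, choose increasing finite Borel partitions $\Q_i$ of $N$, with cells of diameter at most $2^{-i}$, such that a ball of radius $2^{-i}s$ with $s\ge1$ meets at most $C_0s^d$ cells.

Since $\mu$ is $G$-invariant, $m_n$ is independent of $\epsilon$. Writing $\mathrm H$ for entropy, we get
$$nh=\lim_{i\to\infty}\Bigl[\mathrm H\bigl(\Q_i(x_n)\mid m_n\bigr)-\mathrm H\bigl(\Q_i(x_n)\mid m_n,\epsilon\bigr)\Bigr].$$
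The first term equals $\mathrm H(\Q_i(x_0)\mid m_0,\epsilon)$, by stationarity and the independence of $y_0$ from $\epsilon$. Also, $(m_n,\epsilon)$ and $(m_0,\epsilon)$ determine each other. So the bracket is at most $\mathrm H(\Q_i(x_0)\mid\Q_i(x_n),m_0,\epsilon)$.

We have $x_n=f(x_0)$, where $f=\alpha(z_na^nz_0^{-1},m_0)$ depends only on $(m_0,\epsilon)$. Counting the cells that meet $f^{-1}(\Q_i(x_n))$, we see that the bracket is at most
$$\log C_0+d\,\mathbb E\log^+\sup\bigl\{\|D_x(f^{-1})\|:\operatorname{dist}(x,x_n)\le2^{-i}\bigr\}.$$
The integrand is dominated by $\ell(f)$, which is integrable. Letting $i\to\infty$ gives
$$nh\le\log C_0+d\,\mathbb E\log^+\|(D_{x_0}f)^{-1}\| .$$
The elements $z_0$ and $z_n$ lie in a fixed compact set, so the right side is $o(n)$, by \eqref{zero}. Hence $h=0$.

\step2{The element $v$ preserves $\nu$.}
Let $\eta$ be the law of $y_0$. Since $y_1$ is independent of $\epsilon_1$, we have $a_*\eta=(va)_*\eta=\eta$. So $\eta$ is invariant under $a$ and $v$. Thus $\eta$ is the law of $a^ny_0$, which is the law of $(a^nz_0a^{-n})y$, and $a^nz_0a^{-n}\to e$. The Borel $G$-space $Y$ embeds in a compact metric space with a continuous action \cite[Thm.~2.1.19]{Z}. Letting $n\to\infty$ there, we get $\eta=\nu$.
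\end{proof}

For $y=(m,x)$, let $j(g,y)=\log|\det D_x\alpha(g,m)|$. This is an additive cocycle over $Y$, and $|j(g,y)|\le d\,\Phi_C(m)$ for $g\in C$.

\begin{lem}\label{drift}
Let $e\ne a\in A$, and let $\sigma$ be a probability measure on $Y$ whose projection to $M$ is at most a constant times $\mu$. Then $\int j(a^n,y)\,d\sigma(y)=o(n)$.
\end{lem}

\begin{proof}
Any weak* limit point $\nu$ of $\frac1n\sum_{i<n}a^i_*\sigma$ is $a$-invariant. It belongs to $\Prob_\mu(Y)$, because $a$ is ergodic on $M$. It suffices to show that $J=\int j(a,\cdot)\,d\nu$ is $0$.

The $a$-invariant measures in $\Prob_\mu(Y)$ that give $j(a,\cdot)$ the integral $J$ form a compact convex set. This set is $A$-invariant, because
$$j(a,a'y)-j(a,y)=j(a',ay)-j(a',y)\quad\text{for }a'\in A.$$
By the Markov--Kakutani Theorem, it contains an $A$-invariant measure $\nu'$, which is $G$-invariant by Proposition~\ref{Ainv}. Then $g\mapsto\int j(g,\cdot)\,d\nu'$ is a homomorphism from the perfect group $G$ to $\R$. So $J=0$.
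\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{main}]
Define a unitary representation on $L^2(\mu\times\lambda)$ by $(\pi(g^{-1})\xi)(y)=e^{j(g,y)/2}\xi(gy)$. As in \cite[\S5]{WZ}, choose an invariant vector $\xi_0\ge0$ whose zero set $E$ has minimal measure. Then $L^2(E)$ has no nonzero invariant vector. If $E$ is null, then a multiple of $\xi_0^2\,(\mu\times\lambda)$ is the required measure.

Suppose $E$ is not null. Let $\xi=\pi(\varphi_1)1_E$, and fix $e\ne a\in A$. Let $y$ be distributed by the normalized restriction of $\mu\times\lambda$ to $E$, and let $g,g'$ have density $\varphi_1$, all independently. Then
$$\langle\pi(a^{-n})\xi,\xi\rangle=(\mu\times\lambda)(E)\cdot\mathbb E\,e^{j(g^{-1}a^ng',\,y)/2}.$$
By the cocycle identity and Lemma~\ref{drift},
$$\mathbb E\,j(g^{-1}a^ng',y)=\mathbb E\,j(a^n,g'y)+O(1)=o(n).$$
So Jensen's inequality gives $\langle\pi(a^{-n})\xi,\xi\rangle\ge e^{-o(n)}$. This contradicts Theorem~\ref{decay}.
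\end{proof}

\section{A stability theorem in all dimensions}\label{stab}

In this section, $G$, $M$ and $\alpha$ are as in Theorem~\ref{stability}; no integrability is used. Following \cite{LM}, we place a random geometric object at a small scale near an invariant frame, apply property $(T)$ to its law, and then spread the result over $N$ by connectedness. Lee and Miller use random metrics obtained from the quasi-invariant measures of Shavgulidze and Khafizov \cite{Kha}. We use random compact sets of jets, for which there is a short direct construction.

\begin{notation}
Fix $k\ge1$.
\begin{itemize}
\item A \emph{$k$-frame} on $N$ is the $k$-jet at $0$ of a local diffeomorphism from $\R^d$ to $N$.
\item $\K(N)$ is the Polish space of nonempty compact sets of $k$-frames. The group $\Diff^\infty(N)$ acts continuously on it.
\item For $S\in\K(N)$, $O(S)$ is the interior of the projection of $S$ to $N$.
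\item $Q_s=[-s,s]^d$.
\end{itemize}
\end{notation}

\begin{lem}\label{random}
There is a probability measure $\sigma$ on $\K(\R^d)$ such that:
\begin{enumerate}
\item almost every $S$ lies over $Q_3$, and has $0\in O(S)$; and
\item $\|\phi_*\sigma-\sigma\|\to0$ as $\phi\to\id$ in $C^\infty(Q_3,\R^d)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $r=d+k+1$, and let $\|\cdot\|_s$ be the $C^{r+1}$ norm on $Q_s$. Let $\mathcal P$ be the space of polynomial maps $\R^d\to\R^d$ of degree at most $r$, and let $\mathsf Tf\in\mathcal P$ be the Taylor polynomial of $f$ at $0$. Fix a smooth probability density on $\mathcal P$ that is supported in $\{\|\zeta\|_3\le1\}$. Let $b$ be a large integer. Constants denoted $C$ do not depend on $b$.

\step1{The construction.}
For $c\in I=\Z^d\cap Q_b$, put $A_c(x)=(c+x)/b$. For each word $v$ of length $j\ge0$ in the alphabet $I$, choose $\zeta_v\in\mathcal P$ independently with the given density, and put
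$$\xi_v=\id+\eta_j\zeta_v,\qquad\eta_j=b^{-r-1-kj}.$$
Define $F_\emptyset=\xi_\emptyset$ and $F_{vc}=F_v\circ A_c\circ\xi_{vc}$. Let $S(\xi)$ be the closure of the set of $k$-jets at $0$ of the maps $x\mapsto F_v(b^{|v|}x)$. Let $\sigma$ be its law.

For large $b$, we have $\xi_v(Q_2)\subset Q_3$, $A_c(Q_3)\subset Q_2$ and $\xi_v(Q_1)\supset Q_{1/2}$. If $v=c_1\cdots c_j$ and $c_0=0$, then
$$F_v(b^jx)=f_0\circ\dots\circ f_j(x),\quad\text{where }f_i(x)=b^{-i}\bigl(c_i+\xi_{c_1\cdots c_i}(b^ix)\bigr).$$
On $b^{-i}Q_2$, the derivatives of $f_i-\id$ of orders $1,\dots,k$ are at most $b^{-r-1-i}$. These bounds are summable. So $S(\xi)$ is a compact set of $k$-frames over $Q_3$, and the diameter of $F_v(Q_1)$ is $O(b^{-|v|})$.

The cubes $A_c(Q_{1/2})$ cover $Q_1$, so $F_v(Q_1)\subset\bigcup_cF_{vc}(Q_1)$. Hence every point of $Q_{1/2}$ is a limit of points $F_v(0)$. This proves (1).

\step2{The effect of $\phi$ is a change of the parameters $\xi_v$.}
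Let $\varepsilon=\|\phi-\id\|_3$ be small. Starting from $\phi_\emptyset=\phi$, define
$$\xi'_v=\mathsf T(\phi_v\circ\xi_v),\qquad\psi_v=(\xi'_v)^{-1}\circ\phi_v\circ\xi_v,\qquad\phi_{vc}=A_c^{-1}\circ\psi_v\circ A_c .$$
Here $\psi_v$ is defined on $Q_2$, $\phi_{vc}$ is defined on $Q_3$, and we use the branch of $(\xi'_v)^{-1}$ near the identity. The following estimates show inductively that this makes sense.

The map $\phi_v\circ\xi_v-\xi'_v$ has zero $r$-jet at $0$, so $\|\psi_v-\id\|_2\le C\sup_{Q_2}\|D^{r+1}(\phi_v\circ\xi_v)\|$. Expand this derivative by the chain rule, using $D^{r+1}\xi_v=0$. Every term other than the one with $D^{r+1}\phi_v$ contains a derivative of $\xi_v$ of order at least two. Therefore
$$\|\psi_v-\id\|_2\le C\bigl(\sup\|D^{r+1}\phi_v\|+\eta_{|v|}\|\phi_v-\id\|_3\bigr).$$
On the other hand, rescaling gives
$$\|\phi_{vc}-\id\|_3\le b\,\|\psi_v-\id\|_2,\qquad\sup\|D^{r+1}\phi_{vc}\|\le b^{-r}\|\psi_v-\id\|_2 .$$
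Since $\eta_j\le b^{-r-1}$, we get $\|\psi_{vc}-\id\|_2\le Cb^{-r}\|\psi_v-\id\|_2$. Hence
\begin{equation}\label{error}
\|\phi_v-\id\|_3=O_b\bigl(\varepsilon\,(Cb^{-r})^{|v|}\bigr).
\end{equation}
Build $F'_v$ from $\xi'$ in the way that $F_v$ was built from $\xi$. Induction gives $\phi\circ F_v=F'_v\circ\psi_v$, and $\psi_v$ has the same $r$-jet at $0$ as the identity. So $\phi\,S(\xi)=S(\xi')$.

\step3{The laws of $\xi$ and $\xi'$ are close.}
The map $\phi_v$ depends only on the $\xi_w$ for proper prefixes $w$ of $v$. Once these are given, $\xi_v\mapsto\xi'_v$ is a map on an open subset of $\mathcal P$, at $C^1$ distance at most $C\|\phi_v-\id\|_3$ from the identity. So the conditional law of $\xi'_v$ is within $C\|\phi_v-\id\|_3/\eta_{|v|}$ of the law of $\xi_v$.

Order the words by length, and couple the coordinates one at a time. By \eqref{error}, the distance between the laws of $\xi'$ and $\xi$ is
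$$O_b\Bigl(\varepsilon\sum_{j\ge0}\bigl((2b+1)^d\,Cb^{k-r}\bigr)^j\Bigr).$$
Since $k-r=-d-1$, the series converges when $b$ is large. This proves (2).
\end{proof}

Let $\mathcal I$ be the set of invariant probability measures on $M\times_\alpha\K(N)$ that project to $\mu$.

\begin{lem}\label{seed}
Let $\hat\nu$ be an invariant probability measure on $M\times_\alpha\Fr(N)$ that projects to $\mu$. Suppose its image in $M\times N$ is carried by a Borel set with fibers $Z_m\subset N$. Then some $\Sigma\in\mathcal I$ gives positive measure to $\{(m,S)\mid O(S)\cap Z_m\ne\emptyset\}$.
\end{lem}

\begin{proof}
For a frame $y\colon\R^d\to T_xN$ and $t>0$, put $e_{y,t}(z)=\exp_x(t\,yz)$. This is an embedding of $Q_4$ when $t$ is at most a positive Borel function $t(y)$; for larger $t$, use $e_{y,t(y)}$ instead. Let
$$\Sigma_t=\int\delta_m\times(e_{y,t})_*\sigma\ d\hat\nu(m,y).$$
By Lemma~\ref{random}(1), $\Sigma_t$ gives full measure to the set in the statement.

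For $f=\alpha(g,m)$, the maps $e_{fy,t}^{-1}\circ f\circ e_{y,t}$ converge to the identity in $C^\infty(Q_3,\R^d)$ as $t\to0$. By Lemma~\ref{random}(2), the invariance of $\hat\nu$, and dominated convergence, $\|g_*\Sigma_t-\Sigma_t\|\to0$. Now apply Lemma~\ref{TV}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stability}]
For $S\in\K(N)$, let $S^1$ be the set of $1$-frames that underlie elements of $S$. We attach two objects to $S$. Both are Borel and equivariant under $\Diff^\infty(N)$.
\begin{itemize}
\item Let $\omega_S(x)$ be the supremum of $f(x)$ over the smooth functions $f\colon N\to[0,1]$ that are supported in $O(S)$ and satisfy $\|df\circ y\|\le1$ for all $y\in S^1$. Then $\omega_S$ is Lipschitz, and it is positive exactly on $O(S)$.
\item For $x\in O(S)$, consider the images of the unit ball under the frames in $S^1$ at $x$. The centered ellipsoid of least volume containing them defines an inner product on $T_xN$. This is a Borel metric on $O(S)$, uniformly comparable to the given one. Let $L_S$ be the normalized Liouville measure on its orthonormal frame bundle. (Put $L_S=0$ if $O(S)=\emptyset$.)
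\end{itemize}
For $\Sigma=\int\delta_m\times\Sigma_m\,d\mu$ in $\mathcal I$, put
$$p_\Sigma(m,x)=\int\omega_S(x)\,d\Sigma_m(S),\qquad U^\Sigma_m=\{x\mid p_\Sigma(m,x)>0\}.$$
The function $p_\Sigma$ is $G$-invariant, and is continuous in $x$. Since $N$ is second countable, $O(S)\subset U^\Sigma_m$ for $\Sigma_m$-a.e.\ $S$.

\step1{Some $\Sigma\in\mathcal I$ has $U^\Sigma_m=N$ a.e.}
A countable convex combination of elements of $\mathcal I$ yields the union of the corresponding open sets. So, for a countable base $\{W_i\}$ of $N$, some $\Sigma\in\mathcal I$ maximizes $\sum_i2^{-i}\mu\{m\mid\overline{W_i}\subset U^\Sigma_m\}$. Write $U_m=U_m^\Sigma$ and $p=p_\Sigma$. Then $U^{\Sigma'}_m\subset U_m$ a.e., for every $\Sigma'\in\mathcal I$. By the hypothesis of the theorem, Lemma~\ref{seed}, and ergodicity, $U_m\ne\emptyset$ a.e.

Suppose $U_m\ne N$ on a set of positive measure, and hence a.e. Since $N$ is connected, the invariant set $\{0<p<\delta\}$ has nonempty open fibers for every $\delta>0$. The invariant measure $\int\delta_m\times L_S\,d\Sigma(m,S)$ on $M\times\Fr(N)$ therefore gives positive mass to the frames over this set. Restrict it to those frames, normalize, and project to the compact bundle of complete flags in $TN$. A weak* limit as $\delta\to0$ is an invariant probability measure on flags. It projects to $\mu$, and lies over $\{p=0\}$.

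Over an ergodic component of this measure, the derivative cocycle preserves a flag, so it can be taken to be triangular. By Theorem~\ref{amenable}, it is cohomologous to a cocycle into a compact group. Hence there is an invariant probability measure on $M\times\Fr(N)$ that projects to $\mu$ and lies over $\{p=0\}$. Lemma~\ref{seed} now gives $\Sigma'\in\mathcal I$ with $U^{\Sigma'}_m\not\subset U_m$ on a set of positive measure. This is a contradiction.

\step2{The cocycle is bounded in every $C^k$ norm on a set of positive measure.}
By ergodicity, $\min_xp(m,x)$ is a.e.\ equal to a constant $c_k>0$. So $\Sigma_m\{S\mid x\in O(S)\}\ge c_k$ for every $x$. Choose a compact set $\Omega_k$ of $k$-frames so large that
$$M_k=\bigl\{m\bigm|\Sigma_m\{S\not\subset\Omega_k\}<c_k/2\bigr\}$$
has measure greater than $1-2^{-k-1}$.

Fix $g$. For a.e.\ $m\in M_k\cap g^{-1}M_k$, we have $\Sigma_{gm}=\alpha(g,m)_*\Sigma_m$. So, for every $x\in N$, there is some $S$ with
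$$x\in O(S),\qquad S\subset\Omega_k,\qquad\alpha(g,m)S\subset\Omega_k .$$
Thus $\alpha(g,m)$ maps a $k$-frame at $x$ that belongs to $\Omega_k$ to another element of $\Omega_k$. This bounds the $C^k$ norms of $\alpha(g,m)$ and its inverse, in terms of $\Omega_k$ alone.

Do this for every $k\ge1$, and let $M_0=\bigcap_kM_k$. By the Arzel\`a--Ascoli Theorem, Lemma~\ref{tight} applies. So $\alpha$ is cohomologous to a cocycle into a compact subgroup of $\Diff^\infty(N)$. Averaging over this subgroup gives an invariant smooth metric.
\end{proof}

\begin{cor}\label{thurston}
Let $G$ and $M$ be as in Theorem~\ref{stability}, and let $\alpha\colon G\times M\to\Diff^\infty(N)$ be a Borel cocycle. If every $\alpha(g,m)$ fixes a point $x\in N$, with derivative the identity at $x$, then $\alpha$ is cohomologous to the trivial cocycle.
\end{cor}

\begin{proof}
A frame at $x$ gives an equivariant map $f\colon M\to\Fr(N)$, so Theorem~\ref{stability} applies. After a cohomology, $\alpha$ takes values in a compact group $L$ of isometries, and such a map $f$ still exists. The group $L$ acts freely on $\Fr(N)$, because $N$ is connected. By ergodicity, $f(m)=\phi(m)y_0$ a.e., for a fixed frame $y_0$ and a Borel map $\phi\colon M\to L$. Then $\phi(gm)^{-1}\alpha(g,m)\phi(m)=e$.
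\end{proof}

\section{Other versions of the main theorem}\label{other}

We return to Notation~\ref{standing}, and first complete the proofs of the results in the introduction.

\begin{proof}[Proof of Theorem~\ref{vol}]
Pulling everything back to a finite cover, we may regard the action as one of the group of real points of a simply connected algebraic group. Let $\nu\in\Prob_\mu(M\times_\alpha N)$ be invariant and ergodic. In a Borel trivialization of $TN$, the derivative is a cocycle over $\nu$ with values in $\operatorname{GL}(d,\R)$. Apply Corollary~\ref{superrigid} to it. The homomorphism $\pi$ is trivial, because $d<n(G)$. So there is an invariant measurable field of inner products, and Haar measure on its orthonormal frames lifts $\nu$ to an invariant probability measure on $M\times_\alpha\Fr(N)$. Since $G$ has property $(T)$, Theorem~\ref{stability} applies.
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem~\ref{main}]
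The first assertion provides an invariant measure, and $d<\Rrank G<n(G)$. So Theorem~\ref{vol} applies.
\end{proof}

Every Riemannian circle is isometric to a round one, so the case $d=1$ sharpens Theorem~\ref{WZthm}.

\begin{cor}\label{circle}
Every Borel cocycle $G\times M\to\Diff^\infty(\T)$ is cohomologous, as a cocycle into $\Diff^\infty(\T)$, to a cocycle into $\Isom(\T)$.
\end{cor}

\begin{cor}\label{lattice}
Let
\begin{itemize}
\item $\Gamma$ be a lattice in $G$, not necessarily cocompact; and
\item $M$ be an ergodic $\Gamma$-space with invariant probability measure $\mu$.
\end{itemize}
Then Theorems~\ref{main}, \ref{vol} and~\ref{integrable} hold for Borel cocycles defined on $\Gamma\times M$.
\end{cor}

\begin{proof}
Let $\Gamma$ act on $G\times M$ by $\gamma(g,m)=(g\gamma^{-1},\gamma m)$. The quotient $\hat M$ is an ergodic $G$-space with an invariant probability measure, and $\alpha$ induces a cocycle $\hat\alpha$ on it. Invariant measures on $\hat M\times_{\hat\alpha}N$ correspond to invariant measures on $M\times_\alpha N$, and this correspondence respects the class of the product measure.

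A cohomology from $\hat\alpha$ to $\hat\beta$ is given by a Borel map $\psi\colon G\times M\to H$ with
$$\psi(g\gamma^{-1},\gamma m)=\alpha(\gamma,m)\psi(g,m),\qquad\hat\beta(h,[g,m])=\psi(hg,m)^{-1}\psi(g,m).$$
For each $g$, the cocycle
$$\beta_g(\gamma,m)=\psi(g,\gamma m)^{-1}\alpha(\gamma,m)\psi(g,m)=\hat\beta(g\gamma g^{-1},[g,m])$$
is cohomologous to $\alpha$. If $\hat\beta$ satisfies the conclusion of Theorem~\ref{integrable}, then so does $\beta_g$ for a.e.\ $g$, by Fubini's Theorem. If $\hat\beta$ takes values a.e.\ in a compact group $L$, then $\psi(g,m)L$ is essentially independent of $g$. So $\beta_g$ takes values a.e.\ in $L$, for a.e.\ $g$.
\end{proof}

When $M$ is a point, Corollary~\ref{lattice} recovers Theorem~\ref{known}, with no analysis of the cusps of $G/\Gamma$.

\begin{rem}
The proof of Theorem~\ref{integrable} uses simplicity only through Lemma~\ref{decouple}. It therefore applies to any connected semisimple group of real rank at least two, for actions that satisfy the estimate of that lemma.
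\end{rem}

\begin{rem}
Two questions remain open. For general $G$, we expect the second assertion of Theorem~\ref{main} to hold whenever $d$ is less than the dimension of every nontrivial flag manifold of $G$. We have proved this only for groups locally isomorphic to $\SL(n,\R)$. By Theorems~\ref{vol} and~\ref{integrable}, what is missing is an invariant measure for integrable cocycles. Also, Corollary~\ref{thurston} requires smoothness, so it does not settle the first question of Witte and Zimmer for cocycles of Kazhdan groups that are only $C^1$.
\end{rem}

\end{document}
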